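\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rk}[equation]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OL}{O_\Lambda}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Isom}{Isom}

\title{Subgroup growth of fundamental groups of proper rigid varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any proper rigid analytic variety of dimension $d$ over a complete algebraically closed extension of $\mathbb{Q}_p$, we show that the number of finite \'etale covers of degree $n$ is at most $\exp(c\,n(\log n)^{2d+2})$. No condition is imposed on the ramification of the covers or on the reduction of the variety. Up to the power of the logarithm, this is optimal, and it is the bound predicted by the expected finite generation of the \'etale fundamental group.
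\end{abstract}

\maketitle
\tableofcontents
\numberwithin{equation}{section}

\section{Introduction}\label{sec-intro}

This paper concerns the size of the \'etale fundamental group of a proper rigid analytic variety $X$ over a complete algebraically closed extension $C$ of $\mathbb{Q}_p$. For smooth $X$, this group is expected to be topologically finitely generated; see the introduction of \cite{AHLS}, where the question is attributed to Zavyalov. Let $a_n(X)$ be the number of isomorphism classes of finite \'etale covers of $X$ of degree $n$. Finite generation would imply that $a_n(X)\le\exp(c\,n\log n)$ for some constant $c$. We prove this prediction with a higher power of the logarithm:

\begin{thm}\label{thm-intro}
Let $X$ be a proper rigid analytic variety of dimension $d$ over $C$. There is a constant $c=c(X)$ such that, for all $n\ge2$,
\begin{equation}\label{eq-intro}
a_n(X)\le\exp\bigl(c\,n(\log n)^{2d+2}\bigr).
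\end{equation}
\end{thm}

If $X$ is the product of a curve of genus two and a projective space, then $\pi_1(X)$ surjects onto a free profinite group of rank two, and $a_n(X)\ge n!$. Thus $\log a_n(X)\le n^{1+o(1)}$ holds for every proper $X$, and the exponent $1$ is optimal in every positive dimension. The theorem falls short of finite generation, which we do not prove. For example, it does not bound the number of $\mathrm{PSL}_2(\mathbb{F}_\ell)$-torsors by a polynomial in $\ell$.

For algebraic varieties, one reduces such questions to curves. This is not possible here, since $X$ may contain no proper curve. Nor can one count approximations to the local equations of a cover: the residue field is infinite, and covers of an affinoid, such as $z^p=1+aT$, move in continuous families. Instead, we place the covers of degree $n$ in a family of covers of $X$ over an affinoid. As $X$ is proper, the family is constant along each connected component of its base, and we count the components by B\'ezout's theorem.

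The main point is to do this with only $n(\log n)^{O(1)}$ nonlinear parameters. On each chart of $X$, the almost purity theorem provides about $\log n$ bounded functions $y_j$ on the cover which separate every fiber in a quantitative sense. The traces $\Tr(y^\alpha)$ are bounded functions on the chart. To the precision that we need, they are interpolated from $(\log n)^{O(1)}$ sample points, and our parameters are the values of the $y_j$ above these points. The condition that the interpolated traces still come from a cover is expressed by many further unknowns. These occur only linearly, and so contribute little to the B\'ezout bound.

For the fundamental group, we obtain the following (see Section \ref{sec-app}):

\begin{cor}\label{cor-intro}
Let $X$ be as in Theorem \ref{thm-intro}, and connected. There is a constant $c'$ with the following properties.
\begin{enumerate}
\item For $n\ge2$, the group $\pi_1(X)$ has at most $\exp(c'n(\log n)^{2d+2})$ open subgroups of index $n$.
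\item For $n\ge5$, every continuous quotient of $\pi_1(X)$ that is a finite power of the alternating group $A_n$ is generated by at most $c'(\log n)^{2d+1}$ elements.
\end{enumerate}
\end{cor}

There are two closely related earlier results. Scholze \cite{Sch13} proved the finiteness of the mod $p$ cohomology of proper smooth rigid varieties. Finiteness of cohomology controls the covers of a fixed degree with solvable monodromy, but not the others. Achinger, H\"ubner, Lara, and Stix \cite{AHLS} proved that the tame quotient of $\pi_1(X)$ is finitely generated. Theorem \ref{thm-intro} allows arbitrary monodromy groups and arbitrary wild ramification. For such covers, we know of no published bound when $X$ is not algebraic.

Several ideas are borrowed. The use of toric towers and nested affinoid coverings follows \cite{Sch13}. Encoding an extension by mixed traces of several generators goes back to the work of Ellenberg and Venkatesh \cite{EV} on counting number fields, and logarithmically many generators were used for that problem by Couveignes \cite{Cou} and by Lemke Oliver and Thorne \cite{LOT}. Proposition \ref{prop-sep} is a nonarchimedean form of the leave-one-out argument of \cite{BCMV}. Section \ref{sec-moments} is an approximate version of the classical recovery of a finite set from its moments (cf.\ \cite{CF}).

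\subsection*{Outline of this paper}

In Section \ref{sec-functions}, we construct the functions $y_j$. In Section \ref{sec-moments}, we give inequalities under which a family of approximate traces defines a finite \'etale cover (see Proposition \ref{prop-torsor}). In Section \ref{sec-counting}, we prove a B\'ezout bound for affinoids, eliminate the variable point of a chart from our inequalities, and choose the sample points. These three sections are independent of each other. In Section \ref{sec-main}, we combine them to prove Theorem \ref{thm-intro}. In Section \ref{sec-app}, we deduce Corollary \ref{cor-intro}.

\subsection*{Notation and conventions}

We normalize absolute values by $|p|=1/p$, and regard rigid analytic varieties as strictly analytic spaces in the sense of Berkovich. The letters $\Omega$ and $F$ denote complete algebraically closed extensions of $C$, with valuation rings $\cO_\Omega$ and $\cO_F$. A \emph{geometric point} is a morphism from some $\cM(F)$. A \emph{cover} is a finite \'etale morphism $Y\to X$, where $Y$ need not be connected, and $Y_x$ is its fiber over a geometric point $x$. Over an algebraically closed field, connectedness is preserved by field extensions and by products.

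The norm of a vector, matrix, or polynomial is the largest absolute value of its coefficients. The norm of a linear form on a space of polynomials is its largest absolute value on monomials. On a reduced affinoid $V$ we use the supremum norm, with unit ball $\cO(V)^\circ$. We write $\bD^N$ for the closed unit polydisc. The degree of a reduced algebraic variety is the sum of the degrees of its irreducible components, and B\'ezout's inequality is understood in this sense \cite[Ex.~12.3.1]{Ful}.

\numberwithin{equation}{subsection}

\section{Bounded functions on finite \'etale covers}\label{sec-functions}

In this section, $V=\cM(A)$ is a \emph{toric} affinoid of dimension $d$ over $C$. This means that it has a morphism to $\cM(C\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle)$ which is a composition of rational embeddings and finite \'etale morphisms.

\subsection{Functions concentrated on one sheet}

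Our first goal is the following:

\begin{prop}\label{prop-peak}
There is a constant $K$, depending only on $V$, with the following property. For each $n\ge1$, there is a power $\gamma$ of $p$ with $1<|\gamma|^{-1}\le Kn$ such that every cover $Y\to V$ of degree $n$ has finitely many functions $\varphi_1,\dots,\varphi_M\in\cO(Y)^\circ$ satisfying
\[
\gamma\,\cO_F^{Y_x}\subset\sum_\nu\cO_F\cdot\varphi_\nu|_{Y_x}
\]
for every geometric point $x:\cM(F)\to V$.
\end{prop}

Write $Y=\cM(B)$. We begin with a bound for the trace pairing.

\begin{lem}\label{lem-trace}
For $f\in B$, we have $|f|\le n\,\sup_{b\in B^\circ}|\Tr_{B/A}(fb)|$.
\end{lem}
\begin{proof}
We may assume that $|f|=1$. By considering characteristic polynomials, we see that every element of $B$ attains its norm above the Shilov boundary of $V$. This boundary is finite, and for each point $\xi$ of it there is $u\in A^\circ$ with $|u(\xi)|=1$ and $|u|<1$ at its other points \cite[Prop.~2.4.4]{Ber90}. Choose such a $\xi$, and a point $\zeta$ above it with $|f(\zeta)|=1$.

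Let $\beta\in B\otimes_A\cH(\xi)=\prod_{\zeta'\mapsto\xi}\cH(\zeta')$ have component $f(\zeta)^{-1}$ at $\zeta$, and zero elsewhere. Then $\Tr(f\beta)=[\cH(\zeta):\cH(\xi)]$ is a positive integer at most $n$, so its $p$-adic absolute value is at least $1/n$. Approximate $\beta$ by $b/a$, with $b\in B$, $a\in A$, and $a(\xi)\ne0$. We can arrange that $|b(\zeta')|\le|a(\xi)|$ for all $\zeta'$ above $\xi$, and that $|\Tr(fb)(\xi)|\ge|a(\xi)|/n$. After multiplying $a$ and $b$ by a high power of $u$, we also have $|b|\le|a(\xi)|=|a|\in|C^\times|$. It remains to divide $b$ by a scalar of absolute value $|a|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-peak}]
The algebra
\[
A_\infty=A\,\widehat\otimes_{C\langle T^{\pm1}\rangle}\,C\langle T^{\pm1/p^\infty}\rangle
\]
is perfectoid \cite[Lem.~4.5]{Sch13}. Each of its elements is uniquely a sum $\sum_\alpha f_\alpha T^\alpha$, where $\alpha$ runs over $(\mathbb{Z}[1/p]\cap[0,1))^d$ and the $f_\alpha\in A$ tend to zero. Since $A_\infty^\circ$ is bounded, there is $K_0\ge1$ such that $|f_\alpha|\le K_0$ for all $f\in A_\infty^\circ$ and all $\alpha$. Elements of $B_\infty=B\otimes_AA_\infty$ have similar expansions, with $f_\alpha\in B$. If $f\in B_\infty^\circ$ and $b\in B^\circ$, then $\Tr(fb)\in A_\infty^\circ$ has coefficients $\Tr(f_\alpha b)$. Hence $|f_\alpha|\le K_0n$, by Lemma \ref{lem-trace}.

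By almost purity \cite[Thm.~7.9]{Sch12}, $B_\infty^\circ$ is almost finite \'etale over $A_\infty^\circ$. In particular, $p$ times the diagonal idempotent of $B_\infty\otimes_{A_\infty}B_\infty$ is a finite sum $\sum_i f_i\otimes g_i$ with $f_i,g_i\in B_\infty^\circ$. Let $j$ be the least integer with $p^j\ge K_0n$, and put $\gamma=p^{j+1}$. The functions $p^jf_{i,\alpha}$ lie in $B^\circ$. Let the $\varphi_\nu$ be those of norm greater than $|p\gamma|$.

Let $x$ be a geometric point, and let $L\subset\cO_F^{Y_x}$ be the span of the $\varphi_\nu|_{Y_x}$. Lift $x$ to $A_\infty$ by choosing roots of the $T_l(x)$. For $b\in Y_x$, with characteristic function $1_b$, we obtain
\[
\gamma\,1_b=\sum_{i,\alpha}g_i(b)\,T^\alpha(x)\,p^jf_{i,\alpha}|_{Y_x}\in L+p\gamma\,\cO_F^{Y_x}.
\]
By Nakayama's lemma, $\gamma\,\cO_F^{Y_x}\subset L$. Thus $K=p^2K_0$ works.
\end{proof}

\subsection{Generic coordinates}

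The number $M$ above is at least $n$, which is too large for our purpose. We now replace the $\varphi_\nu$ with a few generic linear combinations.

\begin{prop}\label{prop-sep}
In the setting of Proposition \ref{prop-peak}, let $k=\lceil\log_2n\rceil+d$. Suppose that the elements $t_{j\nu}\in\cO_\Omega$, for $1\le j\le k$ and $1\le\nu\le M$, have algebraically independent reductions over the residue field $\kappa$ of $C$. Put
\[
y_j=\sum_\nu t_{j\nu}\varphi_\nu,\qquad y=(y_1,\dots,y_k).
\]
Then, for every geometric point $x:\cM(F)\to V_\Omega$ and every $b\in Y_x$, there is a polynomial $s$ over $F$, of degree at most $k$ and norm at most $|\gamma|^{-k}$, such that $s(y(b'))=\delta_{bb'}$ for all $b'\in Y_x$.
\end{prop}
\begin{proof}
Let $x_0$ be the image of $x$ in $V$, and let $F_0$ be the closure in $F$ of the algebraic closure of $\cH(x_0)$. It contains all the values $\varphi_\nu(b')$, and its residue field $\kappa_0$ has transcendence degree at most $d$ over $\kappa$. Write $t_j=(t_{j\nu})_\nu$, and let $\tau_j$ be the transcendence degree of $\kappa_0(\bar t_1,\dots,\bar t_j)$ over $\kappa(\bar t_1,\dots,\bar t_j)$. Then $d\ge\tau_0\ge\dots\ge\tau_k\ge0$, and $\tau_j=\tau_{j-1}$ exactly when the entries of $\bar t_j$ are algebraically independent over $\kappa_0(\bar t_1,\dots,\bar t_{j-1})$. The set $J$ of such $j$ has at least $k-d$ elements. The entries of all the $\bar t_j$ with $j\in J$ are jointly algebraically independent over $\kappa_0$.

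By Proposition \ref{prop-peak}, there is a primitive vector $v\in\cO_{F_0}^M$ with
\[
\sum_\nu v_\nu\varphi_\nu(b')=\gamma'\delta_{bb'},\qquad |\gamma|\le|\gamma'|\le1.
\]
Complete $v$ to a basis of $\cO_{F_0}^M$. For $j\in J$, let $z_j$ be the coordinate of $t_j$ along $v$, and let $F_1$ be the field generated over $F_0$ by the other coordinates of these $t_j$. The reductions of the $z_j$ are algebraically independent over the residue field of $F_1$. For $j\in J$, we have $y_j(b')\in\cO_{F_1}$ when $b'\ne b$, whereas $y_j(b)=\beta_j+\gamma'z_j$ with $\beta_j\in\cO_{F_1}$.

The polynomials of degree at most one in each of the variables indexed by $J$ form a space of dimension $2^{|J|}\ge n$. So there is such a polynomial $s_0$ over $F_1$, of norm one, that vanishes at the $n-1$ points $y(b')$ with $b'\ne b$. By the independence of the $\bar z_j$, the number $|s_0(y(b))|$ is the norm of the polynomial $s_0(\beta+\gamma'Z)$. Translation by $\beta$ preserves norms, so this number is at least $|\gamma'|^k$. Take $s=s_0/s_0(y(b))$.
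\end{proof}

\section{Recovering covers from approximate moments}\label{sec-moments}

In this section, we fix integers $n,k,m\ge1$ and a real number $\Lambda\ge2$ which is a power of $p$. We write $\OL(\theta)$ for a quantity of norm at most $\Lambda^c\theta$, where $c$ is an absolute constant. We put
\begin{equation}\label{eq-eta}
\eta=\Lambda^{-q},\qquad\eps=\eta^2,
\end{equation}
where $q$ is a sufficiently large absolute integer. The finitely many constants $c$ below do not depend on $q$, so it can be chosen after them.

\subsection{Configurations and their moments}

Let $P_r$ be the space of polynomials of degree at most $r$ in $y_1,\dots,y_m$, over the field under consideration.

\begin{defn}\label{def-conf}
A \emph{configuration} is a tuple $a=(a_1,\dots,a_n)$ of points of $F^m$. Its \emph{moment functional} is the linear form $\lambda_a(g)=\sum_ig(a_i)$ on $P_{6k}$. For $R\ge1$, we say that $a$ is \emph{$R$-bounded} if $|a_i|^k\le R$ for all $i$. It is \emph{$R$-separated} if, in addition, it has \emph{separators} $s_1,\dots,s_n\in P_k$ with $|s_i|\le R$ and $s_i(a_j)=\delta_{ij}$. Two configurations $a$ and $b$ are \emph{close} if $|a_i-b_i|<\Lambda^{-6}$ for all $i$.
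\end{defn}

\begin{rk}\label{rem-conf}
Closeness is an equivalence relation. Distinct points of a $\Lambda^3$-separated configuration have distance at least $\Lambda^{-6}$, because $1=|s_i(a_i)-s_i(a_j)|\le\Lambda^6|a_i-a_j|$. If polynomials $s_i$ only satisfy $|s_i(a_j)-\delta_{ij}|<1$, then applying a matrix in $\mathrm{GL}_n(\cO_F)$ makes them exact separators, with the same bound on their norms.
\end{rk}

\begin{lem}\label{lem-unique}
Suppose that $a$ is $\Lambda^3$-bounded, that $b$ is $\Lambda^3$-separated, and that $|\lambda_a-\lambda_b|\le\eta$. Then exactly one permutation of the indices makes $b$ close to $a$.
\end{lem}
\begin{proof}
Let $s_i$ be separators for $b$, and consider the matrix $Q=(s_i(a_j))=\OL(1)$. For a coordinate $y_l$, let $D$ and $D'$ be the diagonal matrices with entries $y_l(a_j)$ and $y_l(b_i)$, respectively. Evaluating the two functionals on $s_is_{i'}$ and $y_ls_is_{i'}$ gives
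\[
QQ^t=1+\OL(\eta),\qquad QDQ^t=D'+\OL(\eta).
\]
Hence $Q$ is invertible, and each of its rows has an entry of absolute value at least one. Multiplying the second relation on the right by $(QQ^t)^{-1}Q$, we get $QD=D'Q+\OL(\eta)$. As this holds for all $l$, we have $s_i(a_j)(a_j-b_i)=\OL(\eta)$. So each $b_i$ has distance less than $\Lambda^{-6}$ from some $a_j$. By Remark \ref{rem-conf}, no $a_j$ can serve two different $b_i$, and the lemma follows.
\end{proof}

\subsection{Admissible functionals}

The inequalities below approximate two identities between the trace and the diagonal idempotent of a finite \'etale algebra. It will be essential that they are linear in $e$.

\begin{defn}\label{def-adm}
A linear form $\lambda$ on $P_{6k}$ is \emph{admissible} if $|\lambda|\le1$ and there is $e=e(y,y')\in P_k\otimes P_k$, with $|e|\le\Lambda$, such that
\begin{equation}\label{eq-A}
\bigl|\lambda(gh)-(\lambda\otimes\lambda)\bigl(e\cdot(g\otimes h)\bigr)\bigr|\le\eps
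\end{equation}
for all monomials $g,h\in P_{5k}$ with $gh\in P_{6k}$, and
\begin{equation}\label{eq-B}
\bigl|\lambda(g)-\lambda\bigl(e(y,y)\,g\bigr)\bigr|\le\eps
\end{equation}
for all monomials $g\in P_k$. A \emph{solution} of $\lambda$ is a $\Lambda^3$-separated configuration $a$ with $|\lambda-\lambda_a|\le\eta$.
\end{defn}

\begin{lem}\label{lem-adm}
Let $a$ be a $\Lambda^{1/2}$-separated configuration in $\cO_F^m$. If $|\lambda-\lambda_a|\le\eps/\Lambda$, then $\lambda$ is admissible, and $a$ is a solution of it.
\end{lem}
\begin{proof}
With $e=\sum_is_i\otimes s_i$, the left-hand sides of \eqref{eq-A} and \eqref{eq-B} vanish for $\lambda_a$. Since $|\lambda_a|\le1$ and $|e|\le\Lambda$, passing to $\lambda$ changes them by at most $\eps$.
\end{proof}

\begin{lem}\label{lem-improve}
If an admissible $\lambda$ has a solution, then there is a $\Lambda^2$-separated configuration $a'$ with $|\lambda-\lambda_{a'}|\le\eta/\Lambda$.
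\end{lem}
\begin{proof}
Let $a$ be a solution, with separators $s_i$, and put $\mu=\lambda-\lambda_a$. Suppose that $g,h\in P_{5k}$ vanish at all $a_i$, and that $gh\in P_{6k}$. Then $\lambda\otimes\lambda$ and $\mu\otimes\mu$ agree on $e\cdot(g\otimes h)$, so \eqref{eq-A} gives
\begin{equation}\label{eq-product}
|\lambda(gh)|\le\Lambda\eta^2|g||h|.
\end{equation}
If $g\in P_{4k}$ vanishes together with its gradient at all $a_i$, then Taylor expansion at each $a_i$ gives
\[
g=g\cdot\Bigl(1-\sum_is_i^2\Bigr)+\sum_{i,j,l}\bigl(s_i\,(y_j-a_{ij})\bigr)\cdot\bigl(s_i\,(y_l-a_{il})\,g_{ijl}\bigr),
\]
where $g_{ijl}\in P_{4k-2}$ is $\OL(|g|)$. The bound \eqref{eq-product} applies to every product here, so $\lambda(g)=\OL(\eta^2|g|)$.

Put $u_i=3s_i^2-2s_i^3$ and $u_{il}=s_i^2\,(y_l-a_{il})$. For arbitrary $g\in P_{4k}$, the previous paragraph applies to
\[
g-\sum_ig(a_i)\,u_i-\sum_{i,l}\partial_lg(a_i)\,u_{il}.
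\]
We have $w_i:=\lambda(u_i)=1+\OL(\eta)$ and $v_{il}:=\lambda(u_{il})=\OL(\eta)$. Setting $a'_{il}=a_{il}+v_{il}$, and using Taylor's formula again, we obtain
\begin{equation}\label{eq-weights}
\lambda(g)=\sum_iw_i\,g(a'_i)+\OL(\eta^2|g|)\qquad(g\in P_{4k}).
\end{equation}

By Remark \ref{rem-conf}, $a'$ is $\Lambda^3$-separated. Let $s'_i$ be separators for it. Apply \eqref{eq-A} to $(s'_i,s'_j)$ and \eqref{eq-B} to $s'_i$, and evaluate by means of \eqref{eq-weights}. This gives
\[
w_iw_j\,e(a'_i,a'_j)=w_i\delta_{ij}+\OL(\eta^2),\qquad w_i\,e(a'_i,a'_i)=w_i+\OL(\eta^2).
\]
Since $|w_i|=1$, it follows that
\begin{equation}\label{eq-diagonal}
w_i=1+\OL(\eta^2),\qquad e(a'_i,a'_j)=\delta_{ij}+\OL(\eta^2).
\end{equation}
Thus $\lambda-\lambda_{a'}$ is $\OL(\eta^2)$ on $P_{4k}$. Every monomial in $P_{6k}$ is a product $gh$ of monomials in $P_{3k}$, and then \eqref{eq-A} and \eqref{eq-diagonal} give
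\[
\lambda(gh)=(\lambda_{a'}\otimes\lambda_{a'})\bigl(e\cdot(g\otimes h)\bigr)+\OL(\eta^2)=\lambda_{a'}(gh)+\OL(\eta^2).
\]
Hence $|\lambda-\lambda_{a'}|\le\eta/\Lambda$, and in particular $|\lambda_{a'}|\le1$.

Finally, let $R=\max(1,|a'_1|,\dots,|a'_n|)^k$. By \eqref{eq-diagonal} and Remark \ref{rem-conf}, the polynomials $e(y,a'_i)$ can be corrected to separators $s''_i$ of norm at most $\Lambda R$. Then
\[
|a'_{il}|^{5k}=|\lambda_{a'}(s''_i\,y_l^{5k})|\le\Lambda R.
\]
So $R^4\le\Lambda$, and $a'$ is $\Lambda^2$-separated.
\end{proof}

\subsection{Torsors of solutions}

\begin{prop}\label{prop-torsor}
Let $Z$ be a connected affinoid over $\Omega$, and let $\lambda:P_{6k}\to\cO(Z)$ be $\Omega$-linear. Suppose that $\lambda$ is admissible at every geometric point, and has a solution at one of them. Then, \'etale locally on $Z$, there are tuples of functions that are solutions at every geometric point. Their closeness classes define a finite \'etale torsor $\mathcal{T}(\lambda)\to Z$ under the symmetric group $\mathfrak{S}_n$. Its geometric fibers are the sets of closeness classes of solutions.
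\end{prop}
\begin{proof}
Solutions, together with their separators, are parameterized by an affinoid over $Z$. Its image $Z'\subset Z$ is compact, hence closed, and is nonempty by assumption.

Let $z\in Z'$. The configurations satisfying the conclusion of Lemma \ref{lem-improve}, together with their separators, form a nonempty strictly $\cH(z)$-affinoid space. This has a point over a finite extension of $\cH(z)$. That extension is $\cH(z_1)$ for some \'etale neighborhood $(Z_1,z_1)\to(Z,z)$ \cite[Thm.~3.4.1]{Ber93}. The local ring at $z_1$ has dense image in $\cH(z_1)$, so we can find $a$ and $s_i$, with entries in this local ring, such that
\[
|a_i|^k<\Lambda^3,\qquad|s_i|<\Lambda^3,\qquad|s_i(a_j)-\delta_{ij}|<1,\qquad|\lambda-\lambda_a|<\eta
\]
at $z_1$. These inequalities persist on a neighborhood of $z_1$, and there $a$ is a solution, by Remark \ref{rem-conf}. Since \'etale morphisms are open, $Z'$ is open. Thus $Z'=Z$, and we have the desired local solutions.

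Given two local solutions, the locus where a given permutation makes one close to the other is open. By Lemma \ref{lem-unique}, these loci partition the common domain. We thus obtain locally constant transition functions with values in $\mathfrak{S}_n$. They form a cocycle, because closeness is transitive, and \'etale descent gives $\mathcal{T}(\lambda)$. The description of its fibers follows from Lemma \ref{lem-unique} again.
\end{proof}

\section{B\'ezout bounds, elimination, and interpolation}\label{sec-counting}

In the first two subsections, we work over $\Omega$. For a closed subvariety of a projective space, the special fiber of its flat closure over $\cO_\Omega$ will be called its \emph{reduction}. It has the same Hilbert polynomial as the subvariety, and hence the same dimension.

\subsection{Connected components of affinoids}

\begin{lem}\label{lem-Bezout}
Let $S\subset\bD^N\times\bD^L$, with coordinates $(w,u)$, be defined by finitely many conditions of the forms $f=0$ and $|f|\le1$. Suppose that each $f$ is a polynomial of degree at most $D\ge1$ in $w$, and at most one in $u$. Then $S$ has at most $((L+1)D)^N$ connected components.
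\end{lem}
\begin{proof}
Embed $\bA^{N+L}$ into some $\bA^M$, using all monomials of bidegree at most $(D,1)$ and all the polynomials $f$. The projective closure of the image is $\bP^N\times\bP^L$, embedded by $\cO(D,1)$. Its degree is $\binom{N+L}{N}D^N\le((L+1)D)^N$. The equations $f=0$ define a linear section, and $S$ is the intersection of this section with $\bD^M$. By B\'ezout's inequality, it suffices to show that $Z^\an\cap\bD^M$ has at most $\deg Z$ components, for each irreducible $Z\subset\bA^M$.

Let $d'=\dim Z$. By Noether normalization, there are $d'$ linear forms over the residue field which are finite, as a map to $\bA^{d'}$, on the affine part of the reduction of $Z$. Any lifts of them give a finite morphism $Z^\an\cap\bD^M\to\bD^{d'}$ \cite[Thm.~6.3.5/1]{BGR}. Each connected component of the source has dimension $d'$, and so meets the fiber over $0$. This fiber is finite, and consists of isolated points of a linear section of $Z$. Hence it has at most $\deg Z$ points.
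\end{proof}

\subsection{Eliminating a variable point}

Let $\cV\subset\bA^\nu$ be a reduced closed subvariety of dimension at most $d$. Let $A(w,x)$ be a matrix with $R$ rows, everywhere of rank $R$, and let $b(w,x)$ be a column vector of length $R$. Suppose that their entries are polynomials of degree at most $E\ge1$ in $(w,x)\in\bA^N\times\bA^\nu$. We call an $F$-valued point $(w,x)$ \emph{solvable} if $b(w,x)$ lies in the $\cO_F$-span of the columns of $A(w,x)$.

\begin{prop}\label{prop-elim}
Let $W\subset\Omega^N$ be a finite set such that all points of $W\times\cV(\Omega)$ are solvable. Put $\Delta=(RE)^d\deg\cV$. There is a finite system of polynomial equations in $(w,u)\in\bA^N\times\bA^L$, of degree at most $\Delta RE$ in $w$ and at most one in $u$, where
\[
L\le(N+d+1)(\Delta+1)^{d+1},
\]
with the following properties.
\begin{enumerate}
\item Each $w\in W$ extends to a zero $(w,u)$ of the system with $u\in\cO_\Omega^L$.
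\item If $(w,u)$ is an $F$-valued zero with $|u|\le1$, then $(w,x)$ is solvable for every $x\in\cV(F)$.
\end{enumerate}
\end{prop}

We need one preparatory fact.

\begin{lem}\label{lem-few}
If $Z\subset\bP^t$ is a closed subvariety of dimension at most $j$, then there are linear forms $l_0,\dots,l_j$ over $\cO_\Omega$ such that $\max_i|l_i(z)|=|z|$, for the homogeneous coordinates $z$ of any geometric point of $Z$.
\end{lem}
\begin{proof}
Lift $j+1$ linear forms with no common zero on the reduction of $Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-elim}]
Let $g$ and $h$ be the vectors of $R\times R$ minors of $A$ and of $(A\,|\,b)$, respectively. At any point, the columns of a minor of $A$ of largest absolute value form a basis of the $\cO_F$-span of all columns of $A$. By Cramer's rule, solvability is therefore equivalent to $|h|\le|g|$.

We apply Lemma \ref{lem-few} to the closures of the images of $\bA^N\times\cV$ under $h$ and of $W\times\cV$ under $g$. We get $\cO_\Omega$-linear combinations $h_0,\dots,h_{N+d}$ of the entries of $h$, with $\max|h_i|=|h|$ on $\bA^N\times\cV$. We also get $\cO_\Omega$-linear combinations $g_0,\dots,g_d$ of the entries of $g$, with $\max|g_j|=|g|$ on $W\times\cV$.

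We claim that, for each $w\in W$ and each $i$, there is a form $Q_i(G_0,\dots,G_d,H)$ of degree $\Delta$ over $\cO_\Omega$, in which $H^\Delta$ has coefficient one, such that
\begin{equation}\label{eq-certificate}
Q_i\bigl(g_0(w,x),\dots,g_d(w,x),h_i(w,x)\bigr)=0\quad\text{in }\Omega[\cV].
\end{equation}
Let $\cV_1$ be an irreducible component of $\cV$, and let $Z\subset\bP^{d+1}$ be the closure of its image under $(g_0:\dots:g_d:h_i)$. Then $d':=\dim Z\le d$. Pulling back a general linear section of codimension $d'$ shows that $\deg Z\le(RE)^d\deg\cV_1$. The image of $\cV_1(\Omega)$ is dense in $Z(\Omega)$ for the topology of $\Omega$, so $|H|\le|G|$ on $Z(\Omega)$.

By Lemma \ref{lem-few}, applied to the projection of $Z$ to $\bP^d$, there is a tuple $G'$ of $d'+1$ integral linear forms in $G$ with $|G'|=|G|$ on $Z$. The projection $(G':H)$ is finite on $Z$. Its image is a hypersurface in $\bP^{d'+1}$, of degree at most $\deg Z$, which misses $(0:\dots:0:1)$. So its equation can be taken monic in $H$. For all $G'\in\cO_\Omega^{d'+1}$, all roots of this equation lie in $\cO_\Omega$. As the residue field is infinite, the equation has coefficients in $\cO_\Omega$. Multiplying these equations over all $\cV_1$, and then by a power of $H$, proves the claim.

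Now take for $u$ the coefficients of the $Q_i$ other than those of $H^\Delta$. Expanding \eqref{eq-certificate} in a basis of $\Omega[\cV]$ gives a system with the stated degrees, and the claim gives (1). At a zero with $|u|\le1$, the relations \eqref{eq-certificate} imply that $|h_i|\le\max|g_j|\le|g|$ for all $i$ and $x$. This gives (2).
\end{proof}

\subsection{Interpolation from sample points}

We use a variant of Fekete points.

\begin{lem}\label{lem-interp}
Let $\cV\subset\bA^\nu_C$ be a reduced closed subvariety of dimension $d$. Put $V=\cV^\an\cap\bD^\nu$, and let $V_\rho\ne\emptyset$ be the locus $|x|\le\rho$, where $\rho\in|C^\times|$ and $\rho<1$. There is a constant $K\ge1$ such that, for each $0<\theta\le1/2$, there are points $\sigma_1,\dots,\sigma_J\in V_\rho(C)$ and polynomials $\ell_1,\dots,\ell_J\in C[x]$ with the following properties.
\begin{enumerate}
\item We have $J\le K(\log\theta^{-1})^d$ and $\deg\ell_j\le K\log\theta^{-1}$.
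\item The coefficients of $\ell_j$ have absolute value at most $\theta^{-1}$, and $|\ell_j(x)|\le1$ on $V_\rho$.
\item For $f\in\cO(V)^\circ$, we have $|f-\sum_jf(\sigma_j)\,\ell_j|\le K\theta$ on $V_\rho$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $T$ be the least integer with $\rho^T\le\theta$. Choose $J\ge0$, monomials $\mu_1,\dots,\mu_J$ of degree at most $T$, and points $\sigma_j\in V_\rho(C)$, so as to maximize
\[
\theta^{-J}\,\bigl|\det(\mu_i(\sigma_j))\bigr|.
\]
The maximum exists, by the maximum modulus principle. The $\mu_i$ are linearly independent on $\cV$, so $J=O(T^d)$. Let $\ell_j$ be the element of their span with $\ell_j(\sigma_i)=\delta_{ij}$. This gives (1).

By Cramer's rule, the coefficients and the values of $\ell_j$ are quotients of determinants of sizes $J-1$ and $J$, respectively, by the chosen determinant. So (2) follows from maximality. For a monomial of degree at most $T$, the interpolation error at a point of $V_\rho(C)$ is such a quotient with numerator of size $J+1$, and is therefore at most $\theta$. For a monomial of higher degree, the error is at most $\rho^T\le\theta$, by (2). Finally, by the open mapping theorem, the elements of $\cO(V)^\circ$ are restrictions of convergent power series with uniformly bounded coefficients. This gives (3).
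\end{proof}

\section{Counting covers of proper rigid varieties}\label{sec-main}

\subsection{Rigidity and descent}

We first record two standard consequences of properness.

\begin{lem}\label{lem-rigid}
Let $X$ be smooth, proper, and connected over $\Omega$, let $S$ be a connected affinoid over $\Omega$, and let $\cY\to X\times S$ be a cover. Then the covers $\cY_\tau\to X$, for $\tau\in S(\Omega)$, are all isomorphic.
\end{lem}
\begin{proof}
Fix $\tau_0\in S(\Omega)$, and consider the cover $Z=\Isom(\cY_{\tau_0}\times S,\cY)$ of $X\times S$. By \cite{Kie}, $\cO(Z)$ is a finite $\cO(S)$-algebra. Let $S'$ be its spectrum. Over the infinitesimal neighborhoods of any $\tau\in S(\Omega)$, the cover $Z$ is pulled back from $Z_\tau$. By the theorem on formal functions, the completion of $\cO(Z)$ at $\tau$ is thus $\cO(Z_\tau)\otimes_\Omega\widehat\cO_{S,\tau}$. As $Z_\tau$ is smooth and proper, $S'\to S$ is finite \'etale, with fibers $\pi_0(Z_\tau)$.

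The morphism $Z\to X\times S'$ is then finite \'etale. The identity of $\cY_{\tau_0}$ determines a connected component $S''$ of $S'$ such that this morphism has degree one over $X\times S''$. Since $S''$ surjects onto $S$, every $Z_\tau\to X$ has a section.
\end{proof}

\begin{lem}\label{lem-smooth}
It suffices to prove Theorem \ref{thm-intro} when $X$ is smooth and connected, and $d\ge1$.
\end{lem}
\begin{proof}
By resolution of singularities \cite[Sec.~5]{Tem12}, there is a surjection $X'\to X$, where $X'$ is smooth and proper of dimension at most $d$. A cover of $X$ is determined by its pullback to $X'$ together with its descent datum. Indeed, let $Z=\Isom(Y_1,Y_2)$. An isomorphism of the descent data of $Y_1$ and $Y_2$ defines an open and closed subset of $Z\times_XX'$ which is a union of fibers over $Z$. By compactness, its image in $Z$ is open and closed, and this image has degree one over $X$.

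If $X'\times_XX'$ has $h$ connected components, then a cover of $X'$ of degree $n$ has at most $(n!)^h$ descent data. Hence $a_n(X)\le(n!)^ha_n(X')$. Finally, $a_n$ is multiplicative over connected components, and equals one for a point.
\end{proof}

\subsection{Construction of the parameter space}

From now on, $X$ is smooth, proper, and connected, of dimension $d\ge1$. Constants implicit in $O(\cdot)$ depend only on $X$ and on the charts that we now choose.

By \cite[Lem.~5.3]{Sch13}, there is a finite affinoid covering $\{U_i\}$ of $X$ such that each $U_i$ lies in the interior of a toric affinoid $V_i\subset X$. We may assume that the $U_i$ are connected. We call $(U_i,V_i)$ a \emph{chart of the first kind}. A \emph{chart of the second kind} is a pair $(U,V_i\cap V_j)$, where $i<j$ and $U$ is a connected component of $U_i\cap U_j$. We denote a chart of either kind by $(U_\alpha,V_\alpha)$.

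Every smooth affinoid is the intersection of a smooth affine algebraic variety with the unit polydisc, by Elkik's theorem (see \cite[Thm.~7]{Elk} and \cite[Thm.~3.1.3]{Tem17}). So we can write $V_\alpha=\cV_\alpha^\an\cap\bD^{\nu_\alpha}$, with $\dim\cV_\alpha=d$. Since $X$ has no boundary, $U_\alpha$ is relatively compact in $V_\alpha$. The reduction on $U_\alpha$ of each coordinate is therefore integral over the residue field \cite[Sec.~2.5]{Ber90}, and hence constant, as $U_\alpha$ is connected. After translating the coordinates, we can fix $r<\rho<1$ in $|C^\times|$ such that $|x|\le r$ on every $U_\alpha$.

Let $n\ge2$ and $k=\lceil\log_2n\rceil+d$. Choose $\gamma$ as in Proposition \ref{prop-peak}, for all the $V_i$ at once. Put $\Lambda=|\gamma|^{-2k}$, and define $\eta$ and $\eps$ by \eqref{eq-eta}. Apply Lemma \ref{lem-interp} to each chart, with a common constant $K$ and with $\theta=\eps/(K\Lambda)$. Since $\log\theta^{-1}=O((\log n)^2)$, we obtain $O((\log n)^{2d})$ sample points $\sigma_{\alpha,j}$, and polynomials $\ell_{\alpha,j}$ of degree at most some $T=O((\log n)^2)$.

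Let $m_\alpha$ be $k$ for charts of the first kind, and $2k$ for those of the second kind. Our parameter $w$ consists of a configuration $w_{\alpha,j}$ of $n$ points in $\bD^{m_\alpha}$ for each sample point. Thus $w\in\bD^N$, where
\begin{equation}\label{eq-N}
N=O\bigl(n(\log n)^{2d+1}\bigr).
\end{equation}
For $x$ in $\cV_\alpha$, define
\[
\lambda_\alpha(w,x)=\sum_j\ell_{\alpha,j}(x)\,\lambda_{w_{\alpha,j}}.
\]
This is a linear form on the space $P_{6k}$ in $m_\alpha$ variables. Its norm is at most one when $|x|\le\rho$.

Fix any finite set $\mathcal{C}$ of pairwise nonisomorphic covers of $X$ of degree $n$. Choose $\Omega$ large enough that Proposition \ref{prop-sep} applies to $Y|_{V_i}$, for all $Y\in\mathcal{C}$ and all $i$. This gives a $k$-tuple $y^{(i)}$ of functions on $(Y|_{V_i})_\Omega$. For a chart $\alpha$ of the second kind associated with $i<j$, put $y^{(\alpha)}=(y^{(i)},y^{(j)})$. For either kind of chart, and for any ordering of a geometric fiber $Y_x$, we get a $\Lambda^{1/2}$-separated configuration $y^{(\alpha)}(Y_x)$ in the unit polydisc.

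Ordering the fibers above the sample points in any way, we define a point $w(Y)\in\bD^N(\Omega)$ by $w(Y)_{\alpha,j}=y^{(\alpha)}(Y_{\sigma_{\alpha,j}})$. For each monomial $g$, the function $\Tr g(y^{(\alpha)})$ is an $\cO_\Omega$-linear combination of elements of $\cO(V_\alpha)^\circ$. By Lemma \ref{lem-interp}(3), we therefore have
\begin{equation}\label{eq-true}
\bigl|\lambda_\alpha(w(Y),x)-\lambda_{y^{(\alpha)}(Y_x)}\bigr|\le\eps/\Lambda\qquad\text{whenever }|x|\le\rho.
\end{equation}
In what follows, all spaces are base changed to $\Omega$.

\begin{prop}\label{prop-param}
There is an affinoid $S$, with at most $\exp\bigl(O(n(\log n)^{2d+2})\bigr)$ connected components, and a morphism $w:S\to\bD^N$, with the following properties.
\begin{enumerate}
\item For each $Y\in\mathcal{C}$, the point $w(Y)$ lifts to a point $\tau(Y)\in S(\Omega)$.
\item For each chart $\alpha$, the form $\lambda_\alpha$ is admissible at all geometric points of $U_\alpha\times S$.
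\item Let $\alpha$ be of the second kind, associated with $i<j$. On $U_\alpha\times S$, the restrictions of $\lambda_\alpha$ to the polynomials in the first $k$ and in the last $k$ variables differ from $\lambda_i$ and from $\lambda_j$, respectively, by at most $\eps$.
\end{enumerate}
\end{prop}
\begin{proof}
The inequalities in (3) hold for every $w(Y)$, by \eqref{eq-true}. As functions of $x$, the differences in question lie in a fixed finite-dimensional subspace of $\cO(U_\alpha)$. Choose rational points of $U_\alpha$ maximizing the absolute value of the evaluation determinant of a basis of this subspace. The associated Lagrange basis is bounded by one on $U_\alpha$, so it suffices to impose (3) at these points. Thus (3) amounts to finitely many conditions $|f(w)|\le1$ with $\deg f\le6k$.

For (2), fix $\alpha$. The inequalities \eqref{eq-A} and \eqref{eq-B} for $\lambda_\alpha(w,x)$ have the form
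\[
|b(w,x)-A_0(w,x)\,e|\le\eps.
\]
Here the entries of $b$ are values of $\lambda_\alpha$ on monomials, and those of $A_0$ are such values or products of two of them. As there are at most $\binom{8k}{2k}$ monomials in $P_{6k}$, the number of rows is $R=2^{O(k)}=n^{O(1)}$. Choose an integer $T'=O((\log n)^2)$ with $(\rho/r)^{T'-T}\ge(\eps\theta)^{-1}$. Let $[\Lambda]$, $[\eps]$, and $[r]$ be elements of $C$ with absolute values $\Lambda$, $\eps$, and $r$, and put
\[
A=\Bigl([\Lambda]A_0\ \Big|\ [\eps]1_R\ \Big|\ [\eps](x_1/[r])^{T'}1_R\ \Big|\ \cdots\ \Big|\ [\eps](x_{\nu_\alpha}/[r])^{T'}1_R\Bigr).
\]
This matrix has rank $R$ everywhere, and the entries of $A$ and $b$ have degree $O((\log n)^2)$. A point $(w,x)$ is solvable exactly when there is $e$ such that
\[
|e|\le\Lambda,\qquad|b-A_0e|\le\eps\max(1,|x|/r)^{T'}.
\]
On $\bD^N\times U_\alpha$, this is the admissibility of $\lambda_\alpha$.

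We check that $(w(Y),x)$ is solvable for all $Y\in\mathcal{C}$ and all $x\in\cV_\alpha(\Omega)$. If $|x|\le\rho$, this follows from \eqref{eq-true} and Lemma \ref{lem-adm}. If $|x|>\rho$, then $e=0$ works, because
\[
|b|\le\theta^{-1}\max(1,|x|)^T\le\theta^{-1}(|x|/r)^T\le\eps(|x|/r)^{T'}.
\]
So Proposition \ref{prop-elim} applies to each chart, with $W=\{w(Y):Y\in\mathcal{C}\}$. Altogether, we obtain equations in $w$ and in $L=n^{O(1)}$ further variables $u$, of degree $n^{O(1)}$ in $w$ and at most one in $u$.

Let $S\subset\bD^N\times\bD^L$ be defined by these equations and by the inequalities expressing (3). Then (1), (2), and (3) hold. By Lemma \ref{lem-Bezout}, $S$ has at most $n^{O(N)}$ connected components, and we conclude by \eqref{eq-N}.
\end{proof}

\subsection{Gluing the torsors}

It remains to show that distinct covers give distinct components.

\begin{proof}[Proof of Theorem \ref{thm-intro}]
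By Lemma \ref{lem-smooth}, we may use the above setting. Suppose that $Y,Y'\in\mathcal{C}$, and that $\tau(Y)$ and $\tau(Y')$ lie in the same connected component $S_0$ of $S$. For each chart, $U_\alpha\times S_0$ is connected, and $\lambda_\alpha$ is admissible on it. By \eqref{eq-true}, $\lambda_\alpha$ has solutions above $\tau(Y)$. Hence Proposition \ref{prop-torsor} gives an $\mathfrak{S}_n$-torsor $\mathcal{T}_\alpha$ over $U_\alpha\times S_0$.

Let $\alpha$ be of the second kind, associated with $i<j$. Let $(a,a')$ be a local solution of $\lambda_\alpha$, divided into its first and last $k$ coordinates, and let $b$ be a local solution of $\lambda_i$. Then $a$ is $\Lambda^3$-bounded, and $|\lambda_a-\lambda_b|\le\eta$ by Proposition \ref{prop-param}(3). By Lemma \ref{lem-unique}, a unique permutation makes $b$ close to $a$, and it is locally constant because closeness is an open condition. This defines an isomorphism of torsors $\mathcal{T}_\alpha\cong\mathcal{T}_i$ over $U_\alpha\times S_0$. In the same way, $\mathcal{T}_\alpha\cong\mathcal{T}_j$. Letting $U_\alpha$ run over the components of $U_i\cap U_j$, we obtain isomorphisms
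\[
\psi_{ij}:\mathcal{T}_i\xrightarrow{\ \sim\ }\mathcal{T}_j\quad\text{over }(U_i\cap U_j)\times S_0.
\]

Above $\tau(Y)$, every ordering of a fiber $Y_x$ gives a solution $y^{(\alpha)}(Y_x)$, by \eqref{eq-true}. This identifies the restriction of each $\mathcal{T}_\alpha$ with the torsor of orderings of the fibers of $Y$, and under these identifications every $\psi_{ij}$ is the identity. So the cocycle condition holds above $\tau(Y)$. Every connected component of $(U_i\cap U_j\cap U_l)\times S_0$ meets the fiber above $\tau(Y)$, and hence the cocycle condition holds everywhere.

The $\mathcal{T}_i$ therefore glue to a torsor over $X_\Omega\times S_0$. The associated cover of degree $n$ restricts to $Y_\Omega$ above $\tau(Y)$ and, for the same reason, to $Y'_\Omega$ above $\tau(Y')$. By Lemma \ref{lem-rigid}, $Y_\Omega\cong Y'_\Omega$. The connected components of $\Isom(Y,Y')$ remain connected over $\Omega$, so one of them has degree one over $X$. Thus $Y=Y'$.

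By Proposition \ref{prop-param}, $\#\mathcal{C}\le\exp\bigl(O(n(\log n)^{2d+2})\bigr)$. The implicit constant does not depend on the finite set $\mathcal{C}$, and \eqref{eq-intro} follows.
\end{proof}

\numberwithin{equation}{section}

\section{Applications to fundamental groups}\label{sec-app}

In this section, $X$ is proper and connected, so that its covers correspond to finite continuous $\pi_1(X)$-sets (see \cite{dJ}).

\begin{proof}[Proof of Corollary \ref{cor-intro}]
An open subgroup of index $n$ is the stabilizer of a point in a $\pi_1(X)$-set with $n$ elements. So there are at most $n\,a_n(X)$ such subgroups, which gives (1).

For (2), suppose that $\pi_1(X)$ surjects onto $A_n^t$. The factors define $t$ actions on $n$ letters with distinct kernels, so $t\le a_n(X)$. We now use the argument of Hall \cite{Hal}. Fix two generators of $A_n$, and append to them any $g-2$ elements. This gives $|A_n|^{g-2}$ surjections from the free group of rank $g$ onto $A_n$. Their kernels are distinct, since an automorphism fixing the two generators is trivial. As $A_n$ is simple and nonabelian, their product is again surjective. Hence $A_n^t$ is generated by
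\[
2+\Bigl\lceil\frac{\log t}{\log|A_n|}\Bigr\rceil=O\bigl((\log n)^{2d+1}\bigr)
\]
elements.
\end{proof}

\begin{thebibliography}{BCMV14}

\bibitem[AHLS26]{AHLS}
P.~Achinger, K.~H\"ubner, M.~Lara, and J.~Stix, \emph{Tame fundamental groups of rigid spaces}, arXiv:2608.12601.

\bibitem[BCMV14]{BCMV}
A.~Bhaskara, M.~Charikar, A.~Moitra, and A.~Vijayaraghavan, \emph{Smoothed analysis of tensor decompositions}, Proceedings of STOC 2014, arXiv:1311.3651.

\bibitem[Ber90]{Ber90}
V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Mathematical Surveys and Monographs, vol.~33, American Mathematical Society, 1990.

\bibitem[Ber93]{Ber93}
\bysame, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{78} (1993), 5--161.

\bibitem[BGR84]{BGR}
S.~Bosch, U.~G\"untzer, and R.~Remmert, \emph{Non-Archimedean analysis}, Grundlehren der mathematischen Wissenschaften, vol.~261, Springer-Verlag, 1984.

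\bibitem[CF96]{CF}
R.~E. Curto and L.~A. Fialkow, \emph{Solution of the truncated complex moment problem for flat data}, Mem. Amer. Math. Soc. \textbf{119} (1996), no.~568.

\bibitem[Cou20]{Cou}
J.-M. Couveignes, \emph{Enumerating number fields}, Ann. of Math. (2) \textbf{192} (2020), 487--497.

\bibitem[dJ95]{dJ}
A.~J. de~Jong, \emph{\'Etale fundamental groups of non-Archimedean analytic spaces}, Compositio Math. \textbf{97} (1995), 89--118.

\bibitem[Elk73]{Elk}
R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 553--603.

\bibitem[EV06]{EV}
J.~S. Ellenberg and A.~Venkatesh, \emph{The number of extensions of a number field with fixed degree and bounded discriminant}, Ann. of Math. (2) \textbf{163} (2006), 723--741.

\bibitem[Ful98]{Ful}
W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer-Verlag, 1998.

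\bibitem[Hal36]{Hal}
P.~Hall, \emph{The Eulerian functions of a group}, Quart. J. Math. \textbf{7} (1936), 134--151.

\bibitem[Kie67]{Kie}
R.~Kiehl, \emph{Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie}, Invent. Math. \textbf{2} (1967), 191--214.

\bibitem[LOT22]{LOT}
R.~J. Lemke~Oliver and F.~Thorne, \emph{Upper bounds on number fields of given degree and bounded discriminant}, Duke Math. J. \textbf{171} (2022), 3077--3087.

\bibitem[Sch12]{Sch12}
P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{116} (2012), 245--313.

\bibitem[Sch13]{Sch13}
\bysame, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013), e1.

\bibitem[Tem12]{Tem12}
M.~Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. \textbf{161} (2012), 2207--2254.

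\bibitem[Tem17]{Tem17}
\bysame, \emph{Altered local uniformization of Berkovich spaces}, Israel J. Math. \textbf{221} (2017), 585--603.

\end{thebibliography}

\end{document}
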